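# Algebraic Theories and ∞-Operads as Comonads

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a bar–cobar duality for homotopy-coherent algebraic theories that need not be stable, pointed or grouplike. For any theory $B$, the theories over $B$ with simply connected fibres are equivalent to the coaugmented 2-connected comonads on $B$-algebras, and algebras correspond to coalgebras. The duality restricts to ∞-operads in spaces; for example, $\mathbb E_n$-spaces are comonadic over $\mathbb E_\infty$-spaces precisely when $n\ge 3$. We also deduce that Quillen's description of simply connected rational spaces as algebras over a dg operad extends to every pointed algebraic theory.

## 1. Introduction

Bar–cobar duality replaces an algebraic structure by a coalgebraic structure on a simpler object. A simply connected rational space is determined by its coalgebra of chains [Q], and a reduced operad in spectra by a cooperad [C]. In these examples the simpler object is linear. Operads in spaces come with no linear category, and their most basic algebras, such as the configuration spaces of Euclidean space, are neither connected nor grouplike. In this paper we show that they nevertheless satisfy a duality, and that it applies to all of their algebras.

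Our starting point is the theorem of Gepner, Haugseng and Kock [GHK] that an ∞-operad with space of colours $I$ amounts to an *analytic monad* on the slice $\mathcal S_{/I}$ of the ∞-category of spaces. This is a monad that preserves sifted colimits and weakly contractible limits, and whose unit and multiplication are cartesian. If we keep only the condition on sifted colimits, we get the *algebraic monads*. These are equivalent to ∞-categorical Lawvere theories [Ha], so they also describe groups, rings, and every other finitary equational structure. We will see that this one condition is all that the duality requires.

A map of algebraic monads $f\colon T\to B$ induces an adjunction
$$f_!\colon \mathrm{Alg}_T\rightleftarrows \mathrm{Alg}_B\colon f^*,$$
and hence a comonad $f_!f^*$ on $\mathrm{Alg}_B$, which plays the role of the bar construction. We call $f$ a *thickening* of $B$ if the maps $TX\to BX$ have simply connected fibres. We call a comonad on $\mathrm{Alg}_B$ *2-connected* if it preserves sifted colimits and the fibres of its counit are 2-connected. Our main theorem can then be summarized as follows:

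> *Thickenings of $B$ are 2-connected comonads on $B$-algebras.*

Every theory is a thickening of the theory obtained by replacing its spaces of operations by their fundamental groupoids. The theorem therefore applies to all theories:

> *An algebraic theory is a theory in groupoids together with a comonad.*

It is also possible to tell from the comonad whether a thickening is an operad. Taking for $B$ the monad of $\mathbb E_\infty$-spaces, we get a counterpart of the theorem of [GHK]:

> *Simply connected ∞-operads are analytic comonads on $\mathbb E_\infty$-spaces.*

### 1.1. Overview of Results

**Uniform Cubes.** The proofs rest on one estimate, established in §2. A cube of spaces is *uniform* if its faces are cartesian to an extent that grows linearly with their dimension. We show that every functor between ∞-categories of algebras that preserves sifted colimits also preserves uniform cubes (Proposition 2.2.3).

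**Thickenings and Comonads.** A *coaugmentation* of a comonad $K$ on $\mathrm{Alg}_B$ is a lift of the free $B$-algebra functor to $K$-coalgebras. The main result, proved in §3, is:

**Theorem.** *Let $B$ be an algebraic monad on $\mathcal S_{/I}$.*

1. *The assignment $f\mapsto f_!f^*$ is an equivalence from the ∞-category of thickenings of $B$ to that of coaugmented 2-connected comonads on $\mathrm{Alg}_B$.*
2. *If $f\colon T\to B$ corresponds to $K$, then $f_!$ induces an equivalence $\mathrm{Alg}_T\simeq\mathrm{Coalg}_K(\mathrm{Alg}_B)$.*
3. *If $I$ is a set, every 2-connected comonad has a coaugmentation, and the space of these is 2-connected.*

No connectivity, nilpotence or completeness condition is imposed on the algebras in (2). Together, the three parts show that the coalgebras for any 2-connected comonad are the algebras for a Lawvere theory.

**∞-Operads.** Suppose $B$ is analytic. We call a comonad on $\mathrm{Alg}_B$ *analytic* if its counit is cartesian on free algebras. In §4 we prove:

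**Theorem.** *The duality identifies the ∞-operads over $B$ that are thickenings with the coaugmented 2-connected analytic comonads. In particular, one-coloured ∞-operads with simply connected spaces of operations are equivalent to coaugmented 2-connected analytic comonads on $\mathbb E_\infty$-spaces.*

The connectivity hypothesis cannot be weakened, as the little discs operads show:

**Theorem.** *For $n\geq 1$, the left adjoint of the forgetful functor from $\mathbb E_\infty$-spaces to $\mathbb E_n$-spaces is comonadic if and only if $n\ge3$.*

**Pointed Theories.** In §5 we apply the duality to the stabilization of a theory. After rationalizing, it turns out that on simply connected algebras every theory is an operad:

**Theorem.** *Let $\mathcal D$ be the ∞-category of algebras for an algebraic monad on $\mathcal S$, and suppose $\mathcal D$ is pointed.*

1. *The simply connected objects of $\mathcal D$ are equivalent to the simply connected coalgebras for the comonad $\Sigma^\infty\Omega^\infty$ on $\mathrm{Sp}(\mathcal D)$.*
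2. *The simply connected rational objects of $\mathcal D$ are equivalent to the connected algebras for a connective operad in rational chain complexes.*

### 1.2. Related Work

**Comonadic Descent.** The closest earlier results are those of Ching–Harper [CH] and Blomquist–Harper [BH1, BH2, BH3]. The first describes connected algebras over a connective spectral operad as coalgebras for topological Quillen homology. The others describe simply connected spaces as coalgebras for integral chains, iterated suspension and stabilization. In their ∞-categorical form these four theorems are instances of ours (Remark 5.1.2). Klein–Schwänzl–Vogt [KSV] recognize suspensions by a coherent comultiplication, and Strong [St] proves that the strictification of ∞-groupoids is comonadic.

We take from Ching–Harper and Blomquist–Harper the strategy of estimating the coface and codegeneracy cubes of a cobar construction. Uniform cubes, and the passage between their cartesian and cocartesian descriptions, come from Dundas [D] and Dundas–Goodwillie–McCarthy [DGM], building on Goodwillie [G2]. What we add is that these estimates hold for all theories, including unpointed ones, and that the construction can be reversed, starting from an arbitrary comonad.

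**Algebraic Theories.** Schwede [Sc] identified the stabilization of a pointed simplicial theory with the modules over a connective ring spectrum. Balderrama and Pstrągowski [BP1, BP2] describe the Postnikov tower of a theory by square-zero extensions and show that this description passes to models. They work with Malcev theories, a class that includes theories with an underlying group but not the theory of $\mathbb E_n$-spaces.

**Operads and Calculus.** Bar–cobar duality for reduced operads in spectra is due to Ching [C]; see Heuts [He2] for general stable ∞-categories and for the duality on algebras. Heuts [He1] reproves Quillen's theorem by Goodwillie calculus, and Blans–Blom [BB] construct an operad structure on the derivatives of the identity functor in great generality. Our rational theorem belongs to this circle of ideas, and the splitting of rational Taylor towers on which it relies is well known.

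## 2. Uniform Cubes

### 2.1. Cubes of Spaces

A space is *$k$-connective* if it is $(k-1)$-connected, and a map is $k$-connective if all its fibres are. We use the following standard facts without comment.

- The $k$-connective maps are closed under composition, products, base change and cobase change. They are closed under colimits in the arrow ∞-category of spaces, or of pointed spaces.
- Suppose $gf$ is $k$-connective. Then $g$ is $k$-connective if $f$ is $(k-1)$-connective, and $f$ is $k$-connective if $g$ is $(k+1)$-connective.
- The pushout-product of a $k$-connective map and an $l$-connective map is $(k+l+1)$-connective.

For a finite set $S$, an *$S$-cube* $X$ is a functor on the poset of subsets of $S$. A *$W$-face*, for $W\subseteq S$, is a $W$-cube of the form $W'\mapsto X(W_0\cup W')$ with $W_0$ disjoint from $W$. A cube of spaces is *$k$-cartesian*, respectively *$k$-cocartesian*, if its cartesian, respectively cocartesian, *gap map*
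$$X(\emptyset)\to\lim_{W\ne\emptyset}X(W),\qquad \operatorname*{colim}_{W\neq S}X(W)\to X(S)$$
is $k$-connective. We regard a map of $S$-cubes as a cube with one more direction.

**Theorem 2.1.1** (Goodwillie [G2, Theorems 2.5 and 2.6]). *Let $X$ be an $S$-cube of spaces, with $n=|S|\ge1$. Let $k(W)$, for $\emptyset\neq W\subseteq S$, be integers with $k(W')\le k(W)$ for $W'\subseteq W$.*

1. *If all $W$-faces are $k(W)$-cocartesian, then $X$ is $\min\big(1-n+\sum_\alpha k(W_\alpha)\big)$-cartesian.*
2. *If all $W$-faces are $k(W)$-cartesian, then $X$ is $\min\big(n-1+\sum_\alpha k(W_\alpha)\big)$-cocartesian.*

*The minima are over the partitions $\{W_\alpha\}$ of $S$ into nonempty subsets.*

**Definition 2.1.2.** A *weight* on $S$ is a function $a\colon S\to\{1,2,\dots\}$, and we write $a(W)=\sum_{s\in W}a(s)$. An $S$-cube of spaces is *$a$-uniform* if for every nonempty $W$ its $W$-faces are $(1+a(W))$-cartesian. We say *uniform* when $a$ is constant with value 1. A map of $S$-cubes is *$(a,b)$-uniform* if it is so as a cube, with weight $b$ in the new direction.

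**Lemma 2.1.3.** *A cube is $a$-uniform if and only if for every nonempty $W$ its $W$-faces are $(a(W)+|W|)$-cocartesian. Hence $a$-uniform cubes are closed under products, and under colimits formed in spaces or in pointed spaces.*

*Proof.* Apply Theorem 2.1.1 to a $W$-face. For every partition of $W$ we have
$$1-|W|+\sum_\alpha\big(a(W_\alpha)+|W_\alpha|\big)=1+a(W),\qquad |W|-1+\sum_\alpha\big(1+a(W_\alpha)\big)\ge a(W)+|W|,$$
which gives the two implications. The cartesian condition is preserved by products, and the cocartesian condition by colimits. The colimit in a cocartesian gap map is weakly contractible, so it is the same in spaces and in pointed spaces. ∎

**Lemma 2.1.4.** *Let $g\colon X\to Y$ be a map of $S$-cubes and let $b\geq1$. Each of the following implies that $g$ is $(a,b)$-uniform:*

1. *$Y$ is $a$-uniform, and for every $W\subseteq S$, possibly empty, the restriction of $g$ to any $W$-face is $(1+a(W)+b)$-cartesian.*
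2. *$g$ has a retraction $r$ that is $(a,b+1)$-uniform.*

*Proof.* Restrict to a $W$-face and consider cartesian gap maps. The gap map of $X$ is that of $g$, followed by a base change of that of $Y$. This proves (1). The gap map of $rg$, which is an equivalence, is that of $g$ followed by a base change of that of $r$. This proves (2). ∎

**Lemma 2.1.5.** *Let $g$ be a map of spaces. Suppose that for every $n\geq1$ there is a map of uniform $n$-cubes that is $g$ at the initial vertex and an equivalence at all other vertices. Then $g$ is an equivalence.*

*Proof.* The two cartesian gap maps have the same target and are $(n+1)$-connective. So $g$ is $n$-connective, for every $n$. ∎

The surjections out of $[n]$ in $\boldsymbol\Delta$ form an $n$-cube. Evaluating an $S$-cube $C^\bullet$ of cosimplicial spaces on it gives a cube with $|S|+n$ directions, the *$n$th codegeneracy cube* of $C^\bullet$. We allow $S=\emptyset$.

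**Lemma 2.1.6.** *Let $k\ge0$ and $b\ge2$. If the $n$th codegeneracy cube of $C^\bullet$ is $(k+bn)$-cartesian for all $n\ge1$, then $\operatorname{Tot}C^\bullet\to C^0$ is $(k+b-1)$-cartesian.*

*Proof.* Let $Z^\bullet\to N^\bullet$ be the cartesian gap map of $C^\bullet$, and put
$$E_n=\operatorname{Tot}_nZ\times_{\operatorname{Tot}_nN}\operatorname{Tot}N.$$
The gap map we must estimate is $\lim_n E_n\to E_0$. The gap map of the $n$th codegeneracy cube is the relative matching map
$$m_n\colon Z^n\to N^n\times_{M^nN}M^nZ.$$
By the usual description of the Tot tower [BK, X.6], each fibre of $E_n\to E_{n-1}$ is the space of extensions over $D^n$ of a map from $S^{n-1}$ to a fibre of $m_n$. Hence $E_n\to E_{n-1}$ is $(k+bn-n)$-connective. These numbers are at least $k+b-1$ and tend to infinity, which gives the result. ∎

### 2.2. Cubes of Algebras

For the applications in §5 we also need monads on the ∞-category $\mathcal S_*^{\ge1}$ of connected pointed spaces. From now on, $\mathcal G$ denotes either $\mathcal S_{/I}\simeq\mathrm{Fun}(I,\mathcal S)$, for a space $I$, or $\mathcal S^{\geq1}_*$. Connectivity and uniformity in $\mathcal G$ refer to the underlying spaces, taken at each $i\in I$ in the first case. Sifted colimits in $\mathcal G$ are computed on underlying spaces. Moreover $\mathcal G$ has compact projective generators: the points of $I$ in the first case, and $S^1$ in the second.

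**Definition 2.2.1.** A monad $T$ on $\mathcal G$ is *algebraic* if it preserves sifted colimits. We write $F_T\colon\mathcal G\rightleftarrows\mathrm{Alg}_T\colon V_T$ for the free–forgetful adjunction. A map or a cube of $T$-algebras is $k$-connective or $a$-uniform if its image under $V_T$ is.

The functor $V_T$ is conservative and preserves sifted colimits. Let $\mathcal A_0\subseteq\mathrm{Alg}_T$ be the full subcategory of finite coproducts of free algebras on the generators of $\mathcal G$. Then $\mathrm{Alg}_T\simeq\mathcal P_\Sigma(\mathcal A_0)$. In particular, $\mathrm{Alg}_T$ is presentable and is generated by $\mathcal A_0$ under sifted colimits. A functor on it that preserves sifted colimits is left Kan extended from $\mathcal A_0$ [HTT, §5.5.8].

**Remark 2.2.2.** Let $\Phi\to\Psi$ be a natural transformation of functors $\mathrm{Alg}_T\to\mathcal G$ that preserve sifted colimits. If it is $k$-connective on $\mathcal A_0$, then it is $k$-connective on all algebras.

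**Proposition 2.2.3.** *Let $\Phi,\Psi\colon\mathrm{Alg}_T\to\mathcal G$ preserve sifted colimits, and let $X$ be an $a$-uniform cube of $T$-algebras. Then $\Phi X$ is $a$-uniform. If $\Phi\to\Psi$ is a $(b+1)$-connective natural transformation, with $b\ge1$, then $\Phi X\to\Psi X$ is $(a,b)$-uniform.*

*Proof.* The first statement follows from the second by taking the identity of $\Phi$. We have a coend formula
$$\Phi(A)\simeq\int^{P\in\mathcal A_0}\Phi(P)\otimes\mathrm{Map}(P,A),$$
natural in $\Phi$ and $A$. It exhibits $\Phi X\to\Psi X$ as a colimit of maps of cubes
$$E\otimes Y\to E'\otimes Y,$$
where $e\colon E\to E'$ is $(b+1)$-connective and $Y=\mathrm{Map}(P,X)$ for some $P\in\mathcal A_0$. By Lemma 2.1.3 it suffices to check the cocartesian condition for these maps. Let $g$ be the cocartesian gap map of a $W$-face of $Y$, with $W\neq\emptyset$, and put $w=a(W)+|W|$. We need the following:

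- $E\otimes g$ and $E'\otimes g$ are $w$-connective;
- the tensor of $e$ with any space is $(b+1)$-connective;
- the pushout-product of $e$ and $g$ is $(w+b+1)$-connective.

Suppose $\mathcal G=\mathcal S_{/I}$, and work at a point of $I$, so that $\otimes$ is the product of spaces. The cube $Y$ is a finite product of cubes $(V_TX)_i$, so it is $a$-uniform. Thus $g$ is $w$-connective, and the three conditions follow.

Suppose $\mathcal G=\mathcal S_*^{\geq1}$, so that $E\otimes Y=E\wedge Y_+$. Now $Y$ is a finite power of $\Omega V_TX$, so its $W$-faces are $a(W)$-cartesian. By Theorem 2.1.1(2), $g$ is $(w-1)$-connective. The map $E\wedge g_+$ is a cobase change of the unpointed pushout-product of $g$ with $*\to E$. Since $E$ is connected, $*\to E$ is 0-connective, so $E\wedge g_+$ is $w$-connective. The same holds for $E'$. The maps in the other two conditions are cobase changes of their unpointed versions, which are $(b+1)$-connective and $(w+b+1)$-connective, respectively. ∎

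**Notation 2.2.4.** If $\alpha$ is a natural transformation between endofunctors, we write $\alpha^n$ for the $n$-cube of endofunctors given by its $n$-fold horizontal composite. Thus $\alpha^n(Y)$ is the map of cubes obtained by evaluating $\alpha$ on the cube $\alpha^{n-1}(Y)$.

## 3. Thickenings and Comonads

### 3.1. The Duality Theorem

Fix an algebraic monad $B$ on $\mathcal G$. We write $\mathcal B=\mathrm{Alg}_B$, and $F\dashv V$ for its free–forgetful adjunction. For a map of algebraic monads $f\colon T\to B$, the restriction functor $f^*\colon\mathcal B\to\mathrm{Alg}_T$ preserves limits and sifted colimits. It therefore has a left adjoint $f_!$, and $f_!F_T\simeq F$.

**Definition 3.1.1.** A *thickening* of $B$ is a map of algebraic monads $T\to B$ such that $TX\to BX$ is 2-connective for all $X$. The thickenings span a full subcategory $\mathrm{Thick}(B)$ of $\mathrm{Mnd}(\mathcal G)_{/B}$.

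**Definition 3.1.2.** A comonad $K$ on $\mathcal B$ is *2-connected* if it preserves sifted colimits and its counit $\epsilon\colon K\to\mathrm{id}$ is 3-connective. We write
$$U\colon\mathrm{Coalg}_K(\mathcal B)\rightleftarrows\mathcal B\colon R$$
for the forgetful–cofree adjunction. A *coaugmentation* of $K$ is a functor $c\colon\mathcal G\to\mathrm{Coalg}_K(\mathcal B)$ with an equivalence $Uc\simeq F$. We write $\mathrm{Comnd}^{2}_F(\mathcal B)$ for the ∞-category of coaugmented 2-connected comonads; its morphisms are maps of comonads with an identification of the two coaugmentations of the target.

**Theorem 3.1.3.**

1. *For every thickening $f\colon T\to B$, the functor $f_!\colon\mathrm{Alg}_T\to\mathcal B$ is comonadic.*
2. *The assignment $f\mapsto f_!f^*$ is an equivalence $\mathrm{Thick}(B)\simeq\mathrm{Comnd}_F^2(\mathcal B)$.*
3. *For $m\geq2$, a thickening is $m$-connective if and only if the counit of its comonad is $(m+1)$-connective.*

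We first construct a thickening from a comonad. Comonadicity will be a consequence.

### 3.2. Primitives

In this subsection $(K,c)$ is a coaugmented comonad that preserves sifted colimits and has $(m+1)$-connective counit, with $m\ge2$. Put $\mathcal C=\mathrm{Coalg}_K(\mathcal B)$. This ∞-category is cocomplete and locally small, and $U$ creates colimits. So $c$ preserves colimits. As $\mathcal G$ is presentable, $c$ has a right adjoint
$$\Pi\colon\mathcal C\to\mathcal G$$
by [HTT, Corollary 5.5.2.9 and Remark 5.5.2.10]. We think of $\Pi Y$ as the space of primitive elements of $Y$.

Passing to right adjoints in $Uc\simeq F$ gives $\Pi R\simeq V$. Applying $\Pi$ to the cobar resolution $Y\simeq\operatorname{Tot}(RU)^{\bullet+1}Y$, we obtain
$$\Pi Y\simeq\operatorname{Tot}VK^\bullet UY.\tag{3.1}$$
The $n$th codegeneracy cube of this cosimplicial object is $V\epsilon^n(UY)$. This identification holds coherently, because it holds in the free 2-category on an adjunction, to which every adjunction of ∞-categories extends [RV]. Projecting to degree zero gives a natural map $\Pi\to VU$.

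**Proposition 3.2.1.** *Let $Z$ be a cube in $\mathcal C$ such that $UZ$ is $a$-uniform. Then $\Pi Z\to VUZ$ is $(a,m-1)$-uniform. In particular, $\Pi Y\to VUY$ is $m$-connective for every $Y\in\mathcal C$.*

*Proof.* Apply Proposition 2.2.3 repeatedly to the transformation $V\epsilon$. It shows that $\epsilon^n(UZ)$ is uniform for the weight that is $a$ in the directions of $Z$ and $m$ in the $n$ new directions. So, on a $W$-face of $Z$, the $n$th codegeneracy cube of $VK^\bullet UZ$ is $(1+a(W)+mn)$-cartesian.

Form the totalization in spaces. By Lemma 2.1.6, the map $\operatorname{Tot}VK^\bullet UZ\to VUZ$ is $(a(W)+m)$-cartesian on this face. When $\mathcal G=\mathcal S_*^{\ge1}$, the case $W=\emptyset$ shows that these totalizations are connected. So in both cases they agree with the limits in $\mathcal G$ that appear in (3.1). Now apply Lemma 2.1.4(1). ∎

**Proposition 3.2.2.** *The functor $\Pi$ preserves sifted colimits.*

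*Proof.* Let $\eta\colon\mathrm{id}\to RU$ be the unit. We claim that $U\eta^n(Y)$ is uniform for all $Y$ and $n$. Put $Z=\eta^{n-1}(Y)$ and assume that $UZ$ is uniform. Then $\epsilon\colon KUZ\to UZ$ is uniform with weight 2 in the new direction, by Proposition 2.2.3. The cube $U\eta^n(Y)$ is a section $UZ\to KUZ$ of this map, so it is uniform by Lemma 2.1.4(2). This proves the claim, and Proposition 3.2.1 shows that $\Pi\eta^n(Y)$ is uniform.

Now let $Y=\operatorname{colim}_jY_j$ be a sifted colimit, and consider the map of $n$-cubes
$$\operatorname{colim}_j\Pi\eta^n(Y_j)\to\Pi\eta^n(Y).$$
Both cubes are uniform, the first by Lemma 2.1.3. The vertices of $\Pi\eta^n$ other than the initial one are functors of the form $\Pi RK^lU\simeq VK^lU$, which preserve sifted colimits. By Lemma 2.1.5, $\operatorname{colim}_j\Pi Y_j\to\Pi Y$ is an equivalence. ∎

**Proposition 3.2.3.** *The functor $\Pi$ is conservative.*

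*Proof.* Let $g\colon Y\to Y'$ be a map such that $\Pi g$ is an equivalence. Since $\Pi\to VU$ is 2-connective, so is $VUg$. Suppose $VUg$ is $k$-connective for some $k\ge2$. Then $Ug$ is a uniform 1-cube of weight $k-1$, so by Proposition 3.2.1 the map
$$\Pi Y\to\Pi Y'\times_{VUY'}VUY$$
is $(k+1)$-connective. Its composite with the projection to $\Pi Y'$ is an equivalence, so that projection is $(k+2)$-connective. The projection is the base change of $VUg$ along $\Pi Y'\to VUY'$, which is surjective on components. Hence $VUg$ is $(k+2)$-connective. By induction $VUg$ is an equivalence, and so is $g$. ∎

**Corollary 3.2.4.** *The functor $\Pi$ is monadic, and the monad $T=\Pi c$ is algebraic. There is an $m$-connective map of monads $f\colon T\to B$ such that the equivalence $\mathcal C\simeq\mathrm{Alg}_T$ identifies $U\dashv R$ with $f_!\dashv f^*$.*

*Proof.* The first statement follows from the last two propositions and the monadicity theorem [HA, Theorem 4.7.3.5]. Since $\Pi R\simeq V$, the functor $R$ is restriction along a map of monads $f$. Its underlying transformation is $\Pi c\to VUc\simeq B$, which is $m$-connective by Proposition 3.2.1. ∎

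### 3.3. Descent along a Thickening

**Lemma 3.3.1.** *If $f\colon T\to B$ is an $m$-connective map of algebraic monads, then the unit of $f_!\dashv f^*$ is $m$-connective and the counit is $(m+1)$-connective.*

*Proof.* On $F_TX$ the unit is the map $TX\to BX$. It is therefore $m$-connective on all algebras, by Remark 2.2.2. The counit at $Y$ becomes, after applying $f^*$, a retraction of the unit at $f^*Y$. ∎

*Proof of Theorem 3.1.3.* Let $f\colon T\to B$ be a thickening. By Lemma 3.3.1 the comonad $K=f_!f^*$ is 2-connected. Let $J\colon\mathrm{Alg}_T\to\mathcal C=\mathrm{Coalg}_K(\mathcal B)$ be the comparison functor, so that $UJ\simeq f_!$ and $Jf^*\simeq R$. It preserves colimits, and $c=JF_T$ is a coaugmentation of $K$. Let $\theta\colon V_T\to\Pi J$ be the natural transformation given by
$$\mathrm{Map}(F_TX,A)\to\mathrm{Map}(JF_TX,JA).\tag{3.2}$$
For $A=f^*Y$ this is an equivalence, since both sides are compatibly identified with $\mathrm{Map}(FX,Y)$.

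Let $\nu$ be the unit of $f_!\dashv f^*$ and let $A$ be any $T$-algebra. By Lemma 3.3.1 and Proposition 2.2.3, the cube $\nu^n(A)$ is uniform. By the same proposition so is $f_!\nu^n(A)\simeq UJ\nu^n(A)$, and then so is $\Pi J\nu^n(A)$ by Proposition 3.2.1. All vertices of $\nu^n(A)$ except the initial one lie in the image of $f^*$. Applying Lemma 2.1.5 to
$$\theta\colon V_T\nu^n(A)\to\Pi J\nu^n(A),$$
we see that (3.2) is an equivalence for every $A$.

The free algebras generate $\mathrm{Alg}_T$ under colimits, so $J$ is fully faithful. Its image is closed under colimits and contains the objects $cX$, which generate $\mathcal C$ by Corollary 3.2.4. So $J$ is an equivalence, proving (1).

For (2), recall that $T\mapsto V_T$ is a fully faithful functor from $\mathrm{Mnd}(\mathcal G)^{\mathrm{op}}$ to ∞-categories over $\mathcal G$ [GHK, §A.5]. Dually, comonads on $\mathcal B$ embed in ∞-categories over $\mathcal B$. Let $\mathcal F$ be the ∞-category of factorizations
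$$\mathcal G\to\mathcal C\to\mathcal B$$
of $F$ in $\mathrm{Pr}^{\mathrm L}$. Passing to left adjoints embeds $\mathrm{Thick}(B)$ as a full subcategory of $\mathcal F$. The ∞-category $\mathrm{Comnd}^2_F(\mathcal B)$ is also a full subcategory of $\mathcal F$: its ∞-categories of coalgebras are presentable by Corollary 3.2.4, and any functor between them over $\mathcal B$ preserves colimits.

By (1) and Lemma 3.3.1 the first subcategory is contained in the second. By Corollary 3.2.4 the second is contained in the first. This proves (2), and the same two results give (3). ∎

### 3.4. Existence of Coaugmentations

In this subsection $\mathcal G=\mathcal S_{/I}$ for a set $I$. We show that the coaugmentation is then no restriction on the comonad.

**Theorem 3.4.1.** *The space of coaugmentations of a 2-connected comonad on $\mathcal B$ is 2-connected. In particular, it is nonempty.*

The proof needs a combinatorial lemma. Let $\boldsymbol\Delta_+$ be the category of finite linearly ordered sets, monoidal under ordinal sum, and write $\underline k$ for its object with $k\ge 0$ elements. Give $\mathcal P(\boldsymbol\Delta_+)$ the Day convolution, and let $A$ be the associative algebra represented by $\underline 1$, with unit $u\colon\mathbb 1\to A$. We write $u^{\square k}$ for the $k$-fold pushout-product of $u$.

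In any presentably monoidal ∞-category, the associative algebras are monadic over the objects under $\mathbb 1$. Let $\mathbb J$ denote this monad and $\iota$ its unit. Thus $\mathbb JX$ is the pushout of algebras $\mathrm{Free}(X)\amalg_{\mathrm{Free}(\mathbb 1)}\mathbb 1$, and monoidal functors that preserve colimits commute with $\mathbb J$.

**Lemma 3.4.2.** *For $n\geq1$, the cocartesian gap map $\ell_n$ of $\iota^n(A)$ is the composite of a sequence of maps, indexed by $k\ge n+1$, each a cobase change of a coproduct of copies of $u^{\square k}$.*

*Proof.* Let $\boldsymbol\Delta_+^{\mathrm{inj}}$ be the monoidal subcategory of injections. The map $u$ is left Kan extended from the corresponding map $\mathbb 1\to A_0$ in $\mathcal P(\boldsymbol\Delta_+^{\mathrm{inj}})$, so it suffices to prove the statement there. In that ∞-category
$$(X\otimes Y)(\underline k)\simeq\coprod_{i+j=k}X(\underline i)\times Y(\underline j),$$
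as one checks on representables. So the forgetful functor to $\mathbb N$-graded spaces is monoidal and preserves colimits. For a graded space $X=\mathbb 1\amalg\bar X$ we have $\mathbb JX\simeq\coprod_{r\geq0}\bar X^{\otimes r}$.

The presheaf $A_0$ has one point in degrees 0 and 1 and is empty otherwise. By induction, $\mathbb J^nA_0$ has one point in degree 0, and in degree $k\geq1$ it is the set of labellings of the $k-1$ gaps of $\underline k$ by elements of $\{1,\dots,n\}$. The vertex of $\iota^n(A_0)$ indexed by $W$ consists of the labellings with values in $W$. Hence $\ell_n$ is an inclusion of presheaves of sets whose complement consists of the surjective labellings. These occur only for $k\geq n+1$. The category $\boldsymbol\Delta_+^{\mathrm{inj}}$ is direct and $u^{\square k}$ is the boundary inclusion of the representable presheaf on $\underline k$, so the skeletal filtration gives the result. ∎

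*Proof of Theorem 3.4.1.* A coaugmentation preserves colimits, so it amounts to a coalgebra structure on $P=F(i)$ for each $i\in I$. Fix such a $P$.

The comonad $K$ defines an action of $\boldsymbol\Delta_+$ on $\mathcal B^{\mathrm{op}}$, for which the modules over $\underline 1$ are the $K$-coalgebras. Restrict this action to the full subcategory of objects $K^kP$ and pass to presheaves. Then $P$ acquires an endomorphism algebra $E$ in $\mathcal P(\boldsymbol\Delta_+)$, with
$$E(\underline k)\simeq\mathrm{Map}_{\mathcal B}(P,K^kP).$$
By [HA, §4.7.1], the space of coalgebra structures on $P$ is $\mathrm{Map}_{\mathrm{Alg}}(A,E)$.

The map $\mathrm{Map}(u^{\square k},E)$ is the cartesian gap map of $(V\epsilon^k(P))_i$. It is $(2k+1)$-connective by Proposition 2.2.3. The bar resolution $A\simeq|\mathbb J^{\bullet+1}A|$ gives
$$\mathrm{Map}_{\mathrm{Alg}}(A,E)\simeq\operatorname{Tot}C^\bullet,\qquad C^n=\mathrm{Map}_{\mathbb 1/}(\mathbb J^nA,E).$$
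Here $C^0$ is a fibre of $\mathrm{Map}(u,E)$, so it is 3-connective. The gap map of the $n$th codegeneracy cube is restriction along $\ell_n$. By Lemma 3.4.2 it is the limit of a tower of maps that are $(2k+1)$-connective for $k=n+1,n+2,\dots$, so it is $(2n+3)$-connective. By Lemma 2.1.6, $\operatorname{Tot}C^\bullet\to C^0$ is 4-connective. Hence $\operatorname{Tot}C^\bullet$ is 3-connective. ∎

**Corollary 3.4.3.** *For every 2-connected comonad $K$ on $\mathcal B$ there is a thickening $T\to B$, unique up to equivalence, such that $\mathrm{Coalg}_K(\mathcal B)\simeq\mathrm{Alg}_T$ over $\mathcal B$.* ∎

Algebraic monads on $\mathcal S_{/I}$ are equivalent to $I$-sorted Lawvere theories [Ha]. Applying $\tau_{\le1}$ to the mapping spaces of a theory gives another theory, because $\tau_{\leq1}$ preserves products. We thus get a map $T\to\tau_{\le1}T$, which is a thickening by Remark 2.2.2. Conversely, if $B\simeq\tau_{\le1}B$, then any thickening $T\to B$ identifies $B$ with $\tau_{\le1}T$. This gives:

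**Corollary 3.4.4.** *For every algebraic monad $T$ on $\mathcal S_{/I}$, the ∞-category $\mathrm{Alg}_T$ is comonadic over $\mathrm{Alg}_{\tau_{\le1}T}$. If $B$ is a theory in groupoids, then the algebraic monads $T$ equipped with an equivalence $\tau_{\le1}T\simeq B$ are classified by the coaugmented 2-connected comonads on $\mathrm{Alg}_B$.* ∎

**Remark 3.4.5.** We cannot replace $\tau_{\le1}$ by $\tau_{\le0}$. Let $Z$ be an acyclic space that is not contractible, and put $TX=Z\amalg X$. Then $\tau_{\le0}T$ is the theory of pointed objects, and $f_!$ takes a space under $Z$ to its cofibre. It inverts the map $Z\to *$, so it is not conservative.

## 4. ∞-Operads and Analytic Comonads

### 4.1. Analytic Comonads

In this section $\mathcal G=\mathcal S_{/I}$ for a space $I$, and $B$ is an analytic monad. Recall that a natural transformation is *cartesian* if its naturality squares are pullbacks. By [GHK, §5.3], the ∞-operads with space of colours $I$ are equivalent to the analytic monads on $\mathcal S_{/I}$, with cartesian maps of monads as morphisms. By [Ha], the algebras for the monad are the algebras in spaces for the operad.

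**Definition 4.1.1.** A 2-connected comonad $K$ on $\mathcal B$ is *analytic* if $V\epsilon F\colon VKF\to B$ is cartesian.

**Theorem 4.1.2.** *Let $f\colon T\to B$ be a thickening, with comonad $K$. The following are equivalent:*

1. *$T$ is analytic and $f$ is cartesian, so that $f$ is a map of ∞-operads.*
2. *$K$ is analytic.*

*Consequently, the ∞-category of ∞-operads over $B$ that have space of colours $I$ and are thickenings is equivalent to that of coaugmented 2-connected analytic comonads on $\mathcal B$.*

*Proof.* A transformation $G\to B$ is cartesian if and only if $GX\simeq G1\times_{B1}BX$ for all $X$, where $1$ is the terminal object. Pullback along $BX\to B1$ preserves limits and colimits. So the cartesian transformations to $B$ are closed under limits and colimits in $\mathrm{End}(\mathcal G)_{/B}$.

Assume (1). The bar resolution of the $T$-algebras $f^*FX$ gives $VKF\simeq|BT^\bullet B|$. On $p$-simplices the map to $B$ is the composite $BT^pB\to B^{p+2}\to B$. This is cartesian, because $f$ and the multiplication of $B$ are cartesian and both monads preserve pullbacks. Passing to the colimit gives (2).

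Assume (2). We show by induction that the iterated counit $VK^nF\to B$ is cartesian for all $n$. Put $H=K^nF$ and suppose $VH\to B$ is cartesian. The bar resolution $H\simeq|FB^\bullet VH|$ gives $VKH\simeq|VKFB^\bullet VH|$. On $p$-simplices the map to $B$ is the composite
$$VKFB^pVH\to B^{p+1}VH\to B^{p+2}\to B.$$
The first map is cartesian by (2), the second by the inductive hypothesis, and the third because $B$ is analytic. This completes the induction.

By (3.1) we have $T\simeq\operatorname{Tot}VK^\bullet F$. Since $[0]$ is terminal in $\boldsymbol\Delta$, this is a limit over $B$, with the iterated counits as structure maps. So $f$ is cartesian. It follows that $T\simeq T1\times_{B1}B(-)$ preserves weakly contractible limits. The unit and multiplication of $T$ become cartesian after composing with $f$, so they are cartesian by cancellation of pullbacks. This proves (1).

By the same cancellation, any map of monads over $B$ between two such thickenings is cartesian. The last statement therefore follows from Theorem 3.1.3. ∎

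If $f$ is cartesian, the fibres of $TX\to BX$ are among those of $T1\to B1$. These are the fibres of the maps between the spaces of operations. So a map of ∞-operads with the same colours is a thickening precisely when it has simply connected fibres on operations. For example, every ∞-operad with a set of colours is a thickening of its operad of fundamental groupoids.

The terminal analytic monad on $\mathcal S$ is the monad $\mathrm{Sym}$ of $\mathbb E_\infty$-spaces, and for it we get:

**Corollary 4.1.3.** *The ∞-category of one-coloured ∞-operads $\mathcal O$ such that every $\mathcal O(k)$ is simply connected is equivalent to that of coaugmented 2-connected analytic comonads on $\mathbb E_\infty$-spaces. The $\mathcal O$-algebras in spaces are the coalgebras for the corresponding comonad.* ∎

### 4.2. The Little Discs Operads

**Theorem 4.2.1.** *Let $n\ge1$ and let $f\colon\mathbb E_n\to\mathbb E_\infty$ be the canonical map. The functor $f_!\colon\mathrm{Alg}_{\mathbb E_n}(\mathcal S)\to\mathrm{Alg}_{\mathbb E_\infty}(\mathcal S)$ is comonadic if $n\ge3$, and is not conservative if $n\leq2$.*

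*Proof.* For $n\geq3$ the ordered configuration spaces of $\mathbb R^n$ are simply connected, so Corollary 4.1.3 applies.

Let $Y$ be the Poincaré homology sphere with a point removed. It is acyclic, with fundamental group $SL_2(\mathbb F_5)$.

Suppose $n=1$. For an $\mathbb E_\infty$-space $M$, the space of $\mathbb E_1$-maps $\Omega Y\to M$ is the space of pointed maps from $Y$ to the classifying space of $M^\times$. This is contractible, since $Y$ is acyclic and the target is a loop space. So $f_!$ inverts $\Omega Y\to *$.

Suppose $n=2$, and write $F_2$ and $F_\infty$ for the free algebra functors. The weight 2 component of $F_2(*)\to F_\infty(*)$ is the inclusion $S^1=\mathbb{RP}^1\subset\mathbb{RP}^\infty$. For a space $Z$ under $S^1$, form the pushout of $\mathbb E_2$-spaces
$$A_Z=F_2(*)\amalg_{F_2(S^1)}F_2(Z).$$
Give the point weight 1, and give $S^1$ and $Z$ weight 2. Then $A_Z$ is the realization of the simplicial algebra $F_2(*\amalg(S^1)^{\amalg\bullet}\amalg Z)$, whose structure maps preserve weights. Its weight 2 part is $\mathbb{RP}^1\amalg_{S^1}Z\simeq Z$. On the other hand,
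$$f_!A_Z\simeq F_\infty(*)\amalg_{F_\infty(\mathbb{RP}^\infty)}F_\infty\big(\mathbb{RP}^\infty\amalg_{S^1}Z\big).$$

Choose $S^1\to Y$ representing an element $\sigma$ of order 3. The map $A_Y\to A_*$ is not an equivalence, as we see in weight 2. The map
$$\mathbb{RP}^\infty\amalg_{S^1}Y\to\mathbb{RP}^\infty\amalg_{S^1}*$$
is a homology isomorphism, and its target is simply connected. Its source is also simply connected, because the non-central element $\sigma^2$ normally generates $SL_2(\mathbb F_5)$. So it is an equivalence, and hence so is $f_!A_Y\to f_!A_*$. ∎

## 5. Pointed Theories

### 5.1. Stabilization

Let $\mathcal D$ be the ∞-category of algebras for an algebraic monad on $\mathcal S$ whose value at $\emptyset$ is contractible. Then $\mathcal D$ is pointed, and the forgetful functor lifts to a right adjoint $W\colon\mathcal D\to\mathcal S_*$. We write $L$ for its left adjoint, and $\mathcal D^{\ge2}$ for the full subcategory of algebras whose underlying space is simply connected.

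The functor $WL$ preserves sifted colimits and the zero object. Pointed spaces are the algebras for an algebraic monad on $\mathcal S$, so Proposition 2.2.3 applies to $WL$. Let $Y$ be a $k$-connective pointed space, with $k\geq2$. By Lemma 2.1.3 the pushout square defining $\Sigma Y$ is uniform with both weights equal to $k-1$. Hence
$$WLY\text{ is }k\text{-connective, and }WLY\to\Omega WL\Sigma Y\text{ is }(2k-1)\text{-connective.}\tag{5.1}$$

The stabilization $\mathrm{Sp}(\mathcal D)$ has the compact generator $\Sigma^\infty LS^0$. It is therefore the ∞-category of modules over a ring spectrum $\Gamma$, and $W\Omega^\infty$ is the underlying space functor; see [Sc] and [HA, Theorem 7.1.2.1]. Since $\mathcal D$ is compactly generated, we have
$$W\Omega^\infty\Sigma^\infty LY\simeq\operatorname{colim}_n\Omega^nWL\Sigma^nY.$$
So $\Gamma$ is connective, by (5.1). We write $\mathrm{Mod}_\Gamma^{\ge k}$ for the $k$-connective modules.

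**Theorem 5.1.1.** *The functor $\Sigma^\infty\colon\mathcal D^{\ge2}\to\mathrm{Mod}_\Gamma^{\ge2}$ is comonadic.*

*Proof.* Take $\mathcal G=\mathcal S_*^{\ge1}$. The functor $\Omega W\colon\mathcal D^{\ge2}\to\mathcal G$ is conservative and preserves sifted colimits. By (5.1) it has the left adjoint $L\Sigma$. So it is monadic, with algebraic monad $T=\Omega WL\Sigma$. In the same way $\mathrm{Mod}_\Gamma^{\geq2}$ is monadic over $\mathcal G$, with algebraic monad $B=\operatorname{colim}_n\Omega^nWL\Sigma^n$.

The functor $\Omega^\infty\colon\mathrm{Mod}_\Gamma^{\ge2}\to\mathcal D^{\ge2}$ is restriction along the evident map $f\colon T\to B$. The functor $\Sigma^\infty$ takes the free algebras $L\Sigma X$, and hence all of $\mathcal D^{\ge2}$, to 2-connective modules. It therefore restricts to $f_!$.

If $X$ is connected, (5.1) shows that
$$\Omega^nWL\Sigma^nX\to\Omega^{n+1}WL\Sigma^{n+1}X$$
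is $(n+1)$-connective for $n\ge1$. So $f$ is a thickening, and Theorem 3.1.3 applies. ∎

**Remark 5.1.2.** For $\mathcal D=\mathcal S_*$ this is the theorem of [BH3]. The theorems of [BH1] and [BH2] correspond to the maps $\Omega\Sigma\to\widetilde{\mathbb Z}$ and $\Omega\Sigma\to\Omega^{r+1}\Sigma^{r+1}$ of monads on $\mathcal S_*^{\ge1}$. These are thickenings by the Hurewicz and Freudenthal theorems. For a connective spectral operad $\mathcal O$ with $\mathcal O(0)=0$, the theorem of [CH] corresponds to the projection of
$$X\mapsto\Omega^\infty\bigoplus_{k\ge1}\big(\mathcal O(k)\otimes(\Sigma^\infty X)^{\otimes k}\big)_{h\Sigma_k}$$
onto its linear term. This is a thickening because the remaining terms are 2-connective.

### 5.2. Rational Theories Are Operadic

Let $\mathcal D^{\ge2}_{\mathbb Q}\subseteq\mathcal D^{\geq2}$ consist of the algebras with rational homotopy groups. By an operad in $\mathrm{Mod}_{\mathbb Q}$ we mean an associative algebra in symmetric sequences for the composition product, as in [He2, §3].

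**Theorem 5.2.1.** *There is an operad $\mathcal O$ in $\mathrm{Mod}_{\mathbb Q}$, with $\mathcal O(0)=0$ and all $\mathcal O(k)$ connective, and an equivalence*
$$\mathcal D^{\ge2}_{\mathbb Q}\simeq\mathrm{Alg}_{\mathcal O}(\mathrm{Mod}_{\mathbb Q}^{\ge1}).$$
*If $Y$ corresponds to the $\mathcal O$-algebra $N$, then naturally $\Omega^2WY\simeq\Omega^\infty\Sigma^{-1}N$.*

For $\mathcal D=\mathcal S_*$ this is Quillen's theorem [Q], except that we do not identify $\mathcal O$ with the Lie operad.

Put $\Lambda=\mathbb Q\otimes\Gamma$ and $\mathcal M=\mathrm{Mod}_\Lambda^{\ge2}$. Simply connected rational spaces are closed under sifted colimits. Rationalization of simply connected spaces preserves finite products, so it lifts to a left adjoint of the inclusion $\mathcal D_{\mathbb Q}^{\ge2}\subseteq\mathcal D^{\ge2}$. Hence $\mathcal D^{\ge2}_{\mathbb Q}$ and $\mathcal M$ are the algebras for the rationalizations of the monads $T$ and $B$ in the proof of Theorem 5.1.1. The rationalization of $f$ is again a thickening, so Theorem 3.1.3 gives
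$$\mathcal D^{\ge2}_{\mathbb Q}\simeq\mathrm{Coalg}_K(\mathcal M).\tag{5.2}$$
Here $K$ is 2-connected. It is the restriction of the endofunctor $K_0=\mathbb Q\otimes\Sigma^\infty\Omega^\infty$ of $\mathrm{Mod}_\Lambda^{\ge0}$, which preserves sifted colimits and the zero object. We will split $K$, and use the splitting to give it a new coaugmentation.

Call a functor $\mathcal M\to\mathrm{Mod}_\Lambda$ *homogeneous of degree $k$* if it has the form
$$M\mapsto(C\otimes_{\Lambda^{\otimes k}}M^{\otimes k})_{h\Sigma_k}$$
for a $\Sigma_k$-equivariant bimodule $C$, its *coefficient*. By Goodwillie's classification ([G3], [HA, §6.1.4]), these are the $k$-homogeneous functors that preserve filtered colimits, and they form a stable ∞-category equivalent to that of their coefficients.

**Lemma 5.2.2.** *The space of natural transformations between homogeneous functors of different degrees is contractible.*

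*Proof.* Let $G$ and $G'$ have degrees $j>k$. As we work rationally, $G$ is a retract of $H\circ\Delta$, where $H$ is multilinear on $\mathcal M^j$ and $\Delta$ is the diagonal. The diagonal is both left and right adjoint to the direct sum. So it suffices to consider transformations, in either direction, between $H$ and $G'\circ\bigoplus$. The latter is a finite sum of functors that are each constant in some variable. The functor $H$ vanishes when that variable is the zero object, so these spaces of transformations are contractible. ∎

Let $\mathcal E\subseteq\mathrm{End}(\mathcal M)$ be the full subcategory of sums $G=\bigoplus_{k\ge1}G_k$, where $G_k$ is homogeneous of degree $k$ with connective coefficient. It is closed under composition. The values of $G_k$ are $2k$-connective, so the sum is also a product. By Lemma 5.2.2, we have $\mathrm{Map}(G,G')\simeq\prod_k\mathrm{Map}(G_k,G'_k)$ for $G,G'\in\mathcal E$.

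**Lemma 5.2.3.** *The functor $K$ lies in $\mathcal E$, and the counit restricts to an equivalence $K_1\simeq\mathrm{id}$.*

*Proof.* We first show that the Taylor tower of $K_0$ converges on $\mathcal M$. Let $M$ be $r$-connective, with $r\geq2$, and consider the strongly cocartesian $(n+1)$-cube generated by $n+1$ copies of $M\to0$. Its edges are $r$-connective and its higher faces are cartesian. So it is uniform with all weights $r-1$, where we regard $\mathrm{Mod}_\Lambda^{\ge0}$ as an ∞-category of algebras over $\mathcal S$. By Proposition 2.2.3, so is its image under $\Omega^\infty K_0$.

The same estimates hold for the total fibres, in spectra, of the faces of its image under $K_0$. This follows by induction on the dimension of the face. Indeed, the target of a gap map is an iterated extension of total fibres of smaller faces, so it is connective, and $\Omega^\infty$ detects the connectivity of a map of connective spectra.

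Thus the map $K_0\to T_nK_0$ of [G3] is $\varphi(r)$-connective on $r$-connective modules, where $\varphi(r)=1+(n+1)(r-1)$. Applying $T_n$ to a transformation replaces such a bound $\varphi(r)$ by $\varphi(r+1)-n=\varphi(r)+1$. So the map from $K_0$ to $P_nK_0=\operatorname{colim}_jT_n^jK_0$ is $(n+2)$-connective on $\mathcal M$, and the tower converges there. It splits by Lemma 5.2.2, so $K$ is the product of its homogeneous layers $K_k$.

The coefficient of $K_k$ is
$$\operatorname{colim}_r\Sigma^{-rk}\,\mathrm{cr}_kK_0(\Sigma^r\Lambda,\dots,\Sigma^r\Lambda).$$
The cross effect is a retract of $K_0\circ\bigoplus$, so it has connective values. In each variable it is reduced and preserves geometric realizations. Writing $\Sigma M$ as the realization of $M^{\oplus\bullet}$, we see that each suspension in each variable raises its connectivity by one. So the coefficient is connective, and $K\in\mathcal E$.

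Finally, $K_1\simeq\operatorname{colim}_n\Sigma^{-n}K\Sigma^n$ maps to the identity by an equivalence, since every spectrum object $M$ is the colimit of the objects $\Sigma^{-n}\Sigma^\infty\Omega^\infty\Sigma^nM$. ∎

*Proof of Theorem 5.2.1.* The functors of degree 1 form a monoidal subcategory of $\mathcal E$. The right adjoint $G\mapsto G_1$ of its inclusion is monoidal, since $(GG')_1\simeq G_1G'_1$. The counit $K_1\to K$ of this adjunction is therefore a map of comonads. By Lemma 5.2.3 we obtain a map of comonads $\mathrm{id}\to K$, that is, a section
$$t\colon\mathcal M\to\mathcal C=\mathrm{Coalg}_K(\mathcal M)$$
of $U$. Let $\Pi'$ be the right adjoint of $t$.

The composite $tF$ is a coaugmentation of $K$, with right adjoint $V\Pi'$. By Propositions 3.2.2 and 3.2.3, $V\Pi'$ preserves sifted colimits and is conservative. The functor $V$ has the same two properties, so $\Pi'$ does too.

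As in (3.1) we have $\Pi't\simeq\operatorname{Tot}K^\bullet$, where $K^\bullet$ is a cosimplicial object of $\mathcal E$ with codegeneracy cubes $\epsilon^n$. Expanding the composite, write
$$K^n=\bigoplus_{S\subseteq\{1,\dots,n\}}N_S,$$
where $N_S$ collects the terms in which a nonlinear summand of $K$ occurs exactly in the factors indexed by $S$. The $j$th codegeneracy is the projection that kills the $N_S$ with $j\in S$. So the total fibre of $\epsilon^n$ is $N_{\{1,\dots,n\}}$, which is concentrated in degrees $k\ge n+1$.

The degree $k$ part of the Tot tower, formed in $\mathrm{Mod}_\Lambda$, is therefore constant from stage $k-1$ on. Its limit is homogeneous of degree $k$, with a $(1-k)$-connective coefficient $C_k$, and its values are $(k+1)$-connective. It follows that the totalization lands in $\mathcal M$, and that $\Pi't$ is the sum of these homogeneous functors.

The composite of $\Pi'$ with the functor $\mathcal M\to\mathrm{Mod}_{\mathbb Q}^{\ge1}$, $M\mapsto\Sigma^{-1}M$, is a conservative right adjoint that preserves sifted colimits. So it is monadic, and its monad is
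$$N\mapsto\Sigma^{-1}\Pi't(\Lambda\otimes\Sigma N)\simeq\bigoplus_{k\ge1}(\mathcal O(k)\otimes N^{\otimes k})_{h\Sigma_k},\qquad\mathcal O(k)=\Sigma^{k-1}C_k\otimes\mathrm{sgn}.$$
Each $\mathcal O(k)$ is connective. The functor from connective symmetric sequences in positive arities to $\mathrm{End}(\mathrm{Mod}^{\ge1}_{\mathbb Q})$ is monoidal [He2, §3]. It is fully faithful by Goodwillie's classification and Lemma 5.2.2, applied with $\Lambda=\mathbb Q$ after a shift. So the monad structure comes from an operad structure on $\mathcal O$. Together with (5.2), this gives the equivalence.

For the last statement, let $c$ be the original coaugmentation of $K$. The object $c(S^1)$ corepresents $Y\mapsto\Omega^2WY$, and $tF(S^1)$ corepresents $Y\mapsto\Omega^\infty\Sigma^{-1}N$. Both have underlying module $F(S^1)$. By Proposition 3.2.1 the map
$$\mathrm{Map}_{\mathcal C}(c(S^1),Y)\to\mathrm{Map}_{\mathcal M}(F(S^1),UY)$$
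is 1-connective for every $Y$. So the identity of $F(S^1)$ lifts to a map $c(S^1)\to tF(S^1)$, which is an equivalence because $U$ is conservative. ∎
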